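\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}{Hypothesis}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\bA}{\mathbf A}
\newcommand{\bn}{\mathbf n}
\newcommand{\bs}{\boldsymbol\sigma}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\scal}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}

\title[Delocalization of Dirac particles by disorder]{Delocalization of Dirac
particles by disorder in confining magnetic fields}
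\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study two-dimensional massless Dirac operators with a magnetic field of size
$r^{-\alpha}$ and independent random impurities of strength $r^{-\gamma}$.
Without impurities, a radial field with $0<\alpha<1$ localizes the particles.
We prove that for $0<\gamma<\alpha/2$ any amount of disorder creates an interval
of absolutely continuous spectrum. For $\alpha<1/2$ the exponent $\alpha/2$ is
sharp. The same proof gives absolutely continuous spectrum for the Anderson
model on $\Z^2$ when the potential decays like an arbitrarily small power.
\end{abstract}
\maketitle

\section{Introduction}

Because of Klein tunneling, electrostatic walls are poor traps for the charge
carriers of graphene \cite{KNG}. Magnetic fields do better. Let
\[
H_0=\bs\cdot(-i\nabla-\bA)\quad\text{on }L^2(\R^2,\C^2),
\]
where $\bs=(\sigma_1,\sigma_2)$ are Pauli matrices and $\bA$ is a smooth vector
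potential with field $B=\partial_1A_2-\partial_2A_1$. We denote points of the
plane by $\xi$ and put $\scal\xi=(1+|\xi|^2)^{1/2}$. If
\begin{equation}\label{MS}
B(\xi)=B_0\scal{\xi}^{-\alpha},\qquad B_0>0,\quad 0<\alpha<1,
\end{equation}
then $H_0$ has dense pure point spectrum \cite{MiS,Th}. Barbaroux, Mehringer,
Stockmeyer and Taarabt \cite{BMST} proved dynamical localization for a class of
radial fields containing \eqref{MS}: for bounded intervals $I$, all $\kappa>0$
and sufficiently regular $\psi$,
\begin{equation}\label{DL}
\sup_t\big\||\xi|^{\kappa/2}e^{-itH_0}P_I(H_0)\psi\big\|<\infty ,
\end{equation}
where $P_I$ denotes the spectral projection.

These results rest on the conservation of angular momentum, which impurities
destroy. For perturbations that are very regular in the angular variable,
tunneling estimates and time-dependent upper bounds on the moments were obtained
in \cite{CHSV} for Schr\"odinger operators. Tunneling estimates for Dirac
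operators followed in \cite{CPS}. These works do not decide whether the
confinement itself survives.

We answer this question for random impurities. Fix a radial function
$0\le\varphi\in C_0^\infty(\{|\xi|<1/2\})$ with $\|\varphi\|_{L^2}=1$. To each
\emph{site} $x=(j,s)\in\X:=\Z^2\times\{1,2\}$ we attach the state
\[
\varphi_x(\xi)=\exp\Big(i\int_{[j,\xi]}\bA\Big)\varphi(\xi-j)\,e_s
\]
and the projection $\Pi_x$ onto it. Here $e_1,e_2$ is the standard basis of
$\C^2$, and the phase makes the definition gauge covariant. The $\varphi_x$ are
orthonormal. In expressions such as $|x-y|$ we identify a site with its
position. Our operator is
\begin{equation}\label{H}
H=H_0+\lambda\sum_{x\in\X}\scal{x}^{-\gamma}\omega_x\Pi_x .
\end{equation}

\begin{hypothesis}\label{H1}
The $\omega_x$ are independent, identically distributed, real and bounded, with
mean $0$ and variance $1$. The coupling $\lambda>0$ is arbitrary.
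\end{hypothesis}

\begin{hypothesis}\label{H2}
For some $0<\alpha\le1$ and all multi-indices $\nu$ we have
$|\partial^\nu B(\xi)|\le C_\nu\scal\xi^{-\alpha-|\nu|}$.
\end{hypothesis}

No symmetry of $B$ is assumed, and $B=0$ is allowed. At distance $r$ from the
origin, the mean free path is of order $r^{2\gamma}$ and the cyclotron radius
in the field \eqref{MS} is of order $r^\alpha$. Our main theorem says that the
particle escapes when the first length is the shorter one.

\begin{theorem}\label{deloc}
Assume Hypotheses \ref{H1} and \ref{H2}, and let $0<\gamma<\alpha/2$. Then
almost surely $[-\pi,\pi]\subset\sigma_{ac}(H)$.
\end{theorem}

By the RAGE theorem, \eqref{DL} is therefore destroyed by arbitrarily weak
disorder which vanishes at infinity. The number $\pi$ reflects the spacing of
the impurities; by scaling, spacing $a$ gives $[-\pi/a,\pi/a]$. The restriction
on $\gamma$ marks a true transition.

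\begin{theorem}\label{loc}
Assume Hypothesis \ref{H1}. Let $B$ be given by \eqref{MS} with $\alpha<1/2$,
and let $\gamma>\alpha/2$. Then almost surely $\sigma_{ac}(H)=\emptyset$, and
\[
\big\||\xi|^{\kappa/2}e^{-itH}f(H)\psi\big\|^2
\le C\big(\log(2+|t|)\big)^{\kappa/(1-2\alpha)}
\]
for all $\kappa>0$, $f\in C_0^\infty(\R\setminus\{0\})$ and Schwartz $\psi$,
with $C$ independent of $t$. If the law of $\omega_x$ has a density, the
spectrum is almost surely pure point.
\end{theorem}

The proof of Theorem \ref{deloc} also applies to a classical problem without
magnetic field.

\begin{theorem}\label{lattice}
Let $H_0$ be the adjacency operator of $\Z^2$. Assume Hypothesis \ref{H1} and
let $0<\gamma<1/2$. Then almost surely
$\sigma_{ac}(H_0+\lambda\scal x^{-\gamma}\omega_x)=[-4,4]$.
\end{theorem}

For $\gamma>1/2$, absolutely continuous spectrum on $\Z^2$ is due to Bourgain
\cite{Bo1}; see \cite{De} for three dimensions. In that range the particle is
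asymptotically free, whereas for $\gamma<1/2$ it is scattered infinitely often.
Below $1/2$, Bourgain \cite{Bo2} constructed an extended state for a
renormalized model with $\gamma>1/3$ in dimension $d\ge5$. In one dimension the
spectrum is pure point for $\gamma<1/2$ \cite{KLS,BMT}. Two recent preprints
treat $\gamma=0$ with uniformly distributed couplings. They obtain pure point
spectrum on $\Z^2$ \cite{O2}, so that Theorem \ref{lattice} cannot extend to
$\gamma=0$, and absolutely continuous spectrum at weak disorder for $d\ge3$
\cite{O1}. We use neither. To our knowledge, absolutely continuous spectrum in
two dimensions was not known for any $\gamma<1/2$, with or without a field.

Our method has several precursors. Quantum diffusion over finite times was
proved in \cite{ESY,BDH}. Stochastic flows of Green functions are used for
random matrices in \cite{vSW,YY,DYYY}. Absorbing probes go back to B\"uttiker
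\cite{Bu}. Eliminating the vertices of a network in random order, and
controlling the error by a matrix martingale, is an idea of Kyng and Sachdeva
\cite{KS}.

We do not prove that the spectrum in Theorems \ref{deloc} and \ref{lattice} is
\emph{purely} absolutely continuous, and we do not locate the transition for
$\alpha\ge1/2$. The proof uses that each impurity has rank one.

\section{Proof of the delocalization theorems}\label{s2}

We first describe the idea. Replace a random coupling by its average effect,
the complex Born self-energy. The site then absorbs particles, and we call it
\emph{open}. When all sites are open, the Green function can be computed
(Section \ref{s4}). We then \emph{close} the sites, that is, restore their true
couplings, one at a time (Section \ref{s3}). The squared moduli of the Green
function define an electrical network on the open sites. Up to a small
martingale, closing a site does not increase the effective resistances of this
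network. The initial conductivity grows like the mean free path, so the
large-scale resistance to infinity is small. This keeps the Green function
spread out, which in turn keeps the martingale small.

We treat Theorems \ref{deloc} and \ref{lattice} together. In the lattice case
$\X=\Z^2$, $\varphi_x=\delta_x$ and $\alpha=1$. Fix a compact interval
$I\subset(-\pi,\pi)\setminus\{0\}$, or $I\subset(0,4)$ on the lattice, where
negative energies follow by conjugation with $(-1)^{x_1+x_2}$. Let $D$ and
$\varphi_x^0$ denote $H_0$ and $\varphi_x$ for $\bA=0$. The function
\[
m(z)=\scal{\varphi_x^0,(D-z)^{-1}\varphi_x^0},\qquad \Im z>0,
\]
does not depend on $x$. It continues analytically through $I$, and $\Im m>0$ on
$I$. In the Dirac case $\Im m(E)=|E|\hat\varphi(E)^2/4$, where
$\hat\varphi(|k|)=\int e^{-ik\cdot\xi}\varphi(\xi)\,d\xi$ defines an even entire
function which is positive on $[-\pi,\pi]$.

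For a bounded interval $J$, interior elliptic estimates in local radial gauges
give $\|\psi\|_{L^\infty}\le C_J\|\psi\|$ on the range of $P_J(H)$. Hence
\begin{equation}\label{trace}
\|1_{\{|\xi|\le r\}}P_J(H)\|_{\HS}\le C_Jr,\qquad r\ge1 .
\end{equation}

Let $R_0$ be large. In \eqref H we replace $\scal x$ by $\max(\scal x,R_0)$. We
also replace $B$ by $(1-\chi(\cdot/R_0))B+b_0\chi(\cdot/R_0)$, where $\chi$ is a
fixed cutoff equal to $1$ on the unit disc and $b_0=O(R_0^{-\alpha})$ is chosen
to preserve the flux. In a suitable gauge, $H$ changes by a bounded operator $K$
supported in a bounded set. If $\tilde H$ is the new operator, then
$P_J(H)KP_J(\tilde H)$ is trace class for all bounded $J$, by \eqref{trace}. By
Birman's theorem \cite[Theorem XI.10]{RS}, the absolutely continuous parts of
$H$ and $\tilde H$ are unitarily equivalent. Until Section \ref{s5} we work with
the modified operators and keep the names $H,H_0$.

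Put $R_n=2^nR_0$. Fix an integer $N\geq0$ and define
\[
\rho(\xi)=\min\{\max(\scal\xi,R_0),R_{N+2}\},\qquad \mu=\lambda^2\rho^{-2\gamma},
\qquad X_n=\{x: R_n\le\rho_x<R_{n+1}\},
\]
where $\rho_x=\rho(x)$, and likewise $\mu_x=\mu(x)$. We write $X_{\le n}$,
$X_{\ge n}$ for unions of these shells. The set $\Omega=X_{\le N+1}$ is finite,
and $|\partial^\nu B|\le C_\nu\rho^{-\alpha-|\nu|}$. Constants $C,c>0$ are
independent of $R_0$, $N$ and $E\in I$.

For a set $O\subset\X$ of open sites, with finite complement, let
\[
H_O(z)=H_0+\sum_{x\notin O}\sqrt{\mu_x}\,\omega_x\Pi_x
-m(z)\sum_{x\in O}\mu_x\Pi_x .
\]
For $E\in I$ we write $m=m(E)$ and, when the inverse exists,
\[
G_{xy}=\scal{\varphi_x,(H_O(E)-E)^{-1}\varphi_y},\qquad T_{xy}=G_{xy}G_{yx}.
\]
For functions on $O$, the norms $\|\cdot\|_p$ and the scalar product refer to
the weights $\mu_x$. Kernels act by $(Gf)_x=\sum_{y\in O}\mu_yG_{xy}f_y$. For
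real $f,u$ supported in $O\cap\Omega$ we define the energy of the network and
its dual,
\[
\cE(f)=\frac12\sum_{x,y\in O}\mu_x\mu_y|G_{xy}|^2(f_x-f_y)^2,\qquad
\cG(u)=\sup_f\big(2\scal{u,f}-\cE(f)\big).
\]
A superscript $0$ on $G,T,\cE,\cG$ refers to $O=\X$.

\begin{lemma}\label{init}
There is $c_1>0$ such that, for large $R_0$, the operator $H_\X(E)-E$ is
invertible and the following hold.
\begin{itemize}
\item[(i)] $|G^0_{xy}|\le C\scal{x-y}^{-1/2}+\max(\rho_x,\rho_y)^{-c_1}$, and
\[
|G^0_{xx}-m|+\|G^0_{x\cdot}\|_4+\|G^0_{\cdot x}\|_4\le\rho_x^{-c_1}.
\]
\item[(ii)] $\sum_{x:|x-y|\ge r}(|G^0_{xy}|^2+|G^0_{yx}|^2)
\le C\exp(-cr^{1-2\gamma})$ for $r\ge\rho_y/4$.
\item[(iii)] The compression of $T^0$ to $\ell^2(X_{\ge n})$ has norm at most
$R_n^{-c_1}$.
\item[(iv)] If $u$ is supported in $X_{\ge n}\cap\Omega$, then
\[
\cG^0(u)\le(1+R_n^{-c_1})\|u\|_2^2+R_n^{-c_1}\|u\|_1^2 .
\]
\end{itemize}
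\end{lemma}

\begin{proposition}\label{flow}
Let $R_0$ be large, $E\in I$ and $O=X_{\ge N+1}$. With probability at least
$1-R_0^{-1}$, the operator $H_O(E)-E$ is invertible and
$|G_{xy}-G^0_{xy}|\le R_0^{-c}$ for all $x,y$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{deloc} and \ref{lattice}]
Fix a site $o$. For $\Im z>0$ let
\[
F(z)=\scal{\varphi_o,(H-z)^{-1}\varphi_o},\qquad
F_N(z)=\scal{\varphi_o,(H_{X_{\ge N+1}}(z)-z)^{-1}\varphi_o}.
\]
Both functions are analytic with positive imaginary part. As $N\to\infty$ we
have $\|H_{X_{\ge N+1}}(z)-H\|\to0$, so $F_N(z)\to F(z)$. Put
$\Psi(\zeta)=(\zeta-i)/(\zeta+i)$. The functions $\Psi(F_N)$ are bounded by $1$,
so their boundary values converge weak-$*$ to those of $\Psi(F)$. Weak lower
semicontinuity, Fatou's lemma, Lemma \ref{init}(i) and Proposition \ref{flow}
give
\[
\E\int_I|\Psi(F(E+i0))-\Psi(m(E))|\,dE\le CR_0^{-c}.
\]
On $I$ we have $|\Psi(m)|\le1-c$, while $|\Psi(F)|=1$ wherever $F(E+i0)$ is
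real. So the part of $I$ outside the essential support of the absolutely
continuous spectrum has expected measure at most $CR_0^{-c}$. That support does
not depend on $R_0$. We conclude by letting $R_0\to\infty$ and exhausting the
energy range by countably many intervals $I$.
\end{proof}

\section{Removal of the absorption}\label{s3}

Here we prove Proposition \ref{flow}. We need a dimension-free form of the
matrix Freedman inequality \cite{Tr,Mi}.

\begin{lemma}\label{freed}
Let $Z_1,\dots,Z_J$ be an adapted sequence of operators on a separable Hilbert
space, with $\|Z_j\|\le a$ and $\|Z_j\|_{\HS}\le K$. Assume that
$\sum_j\E_{j-1}Z_j^*Z_j\le sa^2$ and $\sum_j\E_{j-1}Z_jZ_j^*\le sa^2$. Then, for
$u\ge2$,
\[
\mathbb P\Big(\max_k\Big\|\sum_{j\le k}(Z_j-\E_{j-1}Z_j)\Big\|>2a(u+s)\Big)
\le JK^2a^{-2}e^{-u}.
\]
\end{lemma}

\begin{proof}
By compression we may assume that the dimension is finite. Let $A_j$ be the
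self-adjoint block matrix whose off-diagonal entries are
$(Z_j-\E_{j-1}Z_j)/2a$ and its adjoint. Put $V_k=\sum_{j\le k}\E_{j-1}A_j^2\le s$
and $Y_k=\sum_{j\le k}A_j-V_k$. Since $\|A_j\|\le1$, we have
$\log\E_{j-1}e^{A_j}\le\E_{j-1}A_j^2$. For a fixed self-adjoint $Y$, Lieb's
concavity theorem gives $\E\tr e^{Y+A}\le\tr e^{Y+\log\E e^A}$ \cite{Tr}. Hence
$\tr e^{Y_k}$ is a supermartingale, and at any stopping time
$\E\tr(e^{Y}-1-Y)\le\E\tr V\le JK^2/2a^2$. When the threshold is first crossed,
$Y$ has an eigenvalue larger than $u$, so $\tr(e^Y-1-Y)\ge e^u/2$.
\end{proof}

\subsection*{The process}
In \emph{stage $n$}, $0\le n\le N$, we close the sites of $X_n$. At each step
we pick $w$ uniformly in $Y:=O\cap X_n$ and reveal $\omega_w$. The final
operator does not depend on the order. Within stage $n$ we write $R=R_n$.

Suppose that closing $w$ produces an increment $Z_w$, a number or an operator.
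We call $\sum_{w\in Y}\E Z_w$ its \emph{drift}, the expectation being over
$\omega_w$. We say that it has \emph{size} $a$ if $\sum_{w\in Y}Z_w^*Z_w$ and
$\sum_{w\in Y}Z_wZ_w^*$ are at most $a^2$ for all possible values of the
$\omega_w$. The sum of $1/|Y|$ over the steps of a stage is at most $C\log R$.
Suppose that $\|Z_w\|_{\HS}\le R^Ca$. By Lemma \ref{freed}, outside an event of
probability $R^Ce^{-\log^2R}$ we have, at all times of the stage,
\begin{equation}\label{conc}
\Big\|\sum_{\text{steps}}Z-\sum_{\text{steps}}\frac{\text{drift}}{|Y|}\Big\|
\le Ca\log^2R .
\end{equation}

Put $\beta=\min(c_1,\gamma)/40$, $\delta=\delta_n=R_n^{-\beta}$, $p=60/\beta$ and
$h_x=G_{xx}-m$. Below we choose a small $\epsilon>0$, and then a large $R_0$.
We show that, with probability at least $1-R_0^{-1}$, the following hold at all
times:
\begin{itemize}
\item[(a)] $|G_{xy}-G^0_{xy}|\le\delta_0^{1/2}$ for all $x,y$, and
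$|G_{xy}-G^0_{xy}|\le\delta$ if $x$ or $y$ is open;
\item[(b)] $\|G_{x\cdot}\|_4^4\le\delta^{5/2}$ and
$\|G_{\cdot x}\|_4^4\le\delta^{5/2}$ for $x\in O$;
\item[(c)] $\|T\|\le\delta^{1/2}$ on $\ell^2(O)$;
\item[(d)] $\|1_Yh\|_p\le\delta^{1.15}$;
\item[(e)] $\cG(u)\le(1+\epsilon)\cG^0(u)$ for $u$ supported in $O\cap\Omega$.
\end{itemize}
They hold initially by Lemma \ref{init}, and (a) implies the proposition. We
stop the process as soon as one of them fails. Thus (a)--(e) may be used to
estimate every increment.

\subsection*{Consequences of (a)--(e)}
The entries of $G$ are bounded. Closing $w$ adds $v_w\Pi_w$ to the operator,
where $v_w=\sqrt{\mu_w}\,\omega_w+m\mu_w$ is small. So invertibility is
preserved, and the new Green function is
\begin{equation}\label{step}
G'_{xy}=G_{xy}-\tau_wG_{xw}G_{wy},\qquad \tau_w=\frac{v_w}{1+v_wG_{ww}}.
\end{equation}
Expanding $\tau_w$ we find
\[
|\tau_w|^2\le C\mu_w,\qquad \E|\tau_w|^2=\mu_w+O(\mu_w^{3/2}),\qquad
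\E\tau_w=-\mu_w\tilde h_w,
\]
with $\tilde h_w=h_w+O(\mu_w^{1/2})$. We set $\tilde h=0$ outside $Y$. On $O$ we
have $\mu\le C\delta^{80}$. Both $\|1_Y\|_p$ and $\max_Y\mu^{-1/p}$ are at most
$R^{3/p}=\delta^{-0.05}$. Hence (d) gives
\begin{equation}\label{htilde}
\|\tilde h\|_p\le2\delta^{1.15},\qquad\|\tilde h\|_\infty\le2\delta^{1.1}.
\end{equation}

Taking the imaginary part of the resolvent gives, for every site $x$, the Ward
identity
\begin{equation}\label{ward}
\|G_{x\cdot}\|_2^2=\|G_{\cdot x}\|_2^2=d_x:=\frac{\Im G_{xx}}{\Im m}.
\end{equation}
Here $d_x\le C$, and $d_x=1+O(\delta)$ on $O$. In the same way
$\Im G=(\Im m)GG^*$ on $\ell^2(O)$, so $\|G\|\le C$.

By (a) and Lemma \ref{init}(i), $|G_{xy}|+|G_{yx}|\le C\delta$ for all $y\in O$
with $|y-x|\ge\delta^{-2}$. The remaining $y\in O$ have total weight at most
$C\delta^{76}$. Therefore, for every $x$,
\begin{equation}\label{46}
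\|G_{x\cdot}\|_4^4\le C\delta^2,\qquad\|G_{x\cdot}\|_6^6\le C\delta^4 .
\end{equation}
Let $G^\circ$ be $G$ with its diagonal removed. If $K$ is $G$, $G^\circ$ or the
transpose of one of them, then $\|Kf\|_2+\|Kf\|_\infty\le C\|f\|_2$ by
\eqref{ward}. The same splitting thus gives
\begin{equation}\label{star}
\sum_{y\in O}\mu_y|G_{xy}|^2|(Kf)_y|^2\le C\delta^2\|f\|_2^2 .
\end{equation}
Both \eqref{46} and \eqref{star} also hold for columns.

From (e) and Lemma \ref{init}(iv) we get
\begin{equation}\label{sob}
\cG(u)\le(1+2\epsilon)\|u\|_2^2+\delta^4\|u\|_1^2 .
\end{equation}
Let $P_{xy}=\frac12(|G_{xy}|^2+|G_{yx}|^2)$, compressed to $O\cap\Omega$. By
\eqref{ward}, $\cE(f)=\scal{f,(d-P)f}$. Since $\cE(f)\ge2\|f\|_2^2-\cG(f)$, it
follows that
\begin{equation}\label{mix}
\scal{f,Pf}\le3\epsilon\|f\|_2^2+\delta^4\|f\|_1^2 .
\end{equation}

Call a quantity \emph{negligible} if it is smaller than every power of $1/R$.
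We have $G_{xy}-G^0_{xy}=-\sum_{u\notin O}G_{xu}v_uG^0_{uy}$, and similarly with
$G$ and $G^0$ exchanged on the right. The closed sites lie in $X_{\le n}$. By
Lemma \ref{init}(ii), uniformly in $x$,
\begin{equation}\label{local}
\sum_{y\in X_{\ge n+2}}\big(|G_{xy}-G^0_{xy}|^2+|G_{yx}-G^0_{yx}|^2\big)
\quad\text{is negligible.}
\end{equation}
This uses only that the entries are bounded, so it also holds at the stopping
time. It has two consequences. First, in stage $n$ we need \eqref{conc} only for
the polynomially many entries and rows with $|x|,|y|\le R_{n+3}$. So
\eqref{conc} holds for all the increments below, in all stages, with probability
at least $1-R_0^{-1}$. We work on this event. Second, in stage $n$ the rows and
columns of open sites have changed appreciably \emph{only during stages $n-1$
and $n$}.

We now show that (a)--(e) hold after each step that is carried out.

\subsection*{The entries}
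The increment $-\tau_wG_{xw}G_{wy}$ has drift at most $C\delta^{1.1}$, by
\eqref{htilde} and \eqref{ward}. It has size
\begin{equation}\label{size}
C\|G_{x\cdot}\|_4\|G_{\cdot y}\|_4 .
\end{equation}
By \eqref{46} and (b), this is at most $C\delta$ in general, $C\delta^{9/8}$
while one of the two sites is open, and $C\delta^{5/4}$ while both are open. So
every entry changes in total by at most
$C\sum_n\delta_n\log^2R_n\le\delta_0^{1/2}$. An entry with an open site has
changed by at most $C\delta^{1.1}\log^2R\le\delta$. This is (a).

\subsection*{The fourth moments}
Let $x$ be open, $F=G_{x\cdot}$ and $\Phi=\|F\|_4^4$. By \eqref{step} and
\eqref{ward}, the increase of $\Phi$ is at most
\[
Z_w=-4\Re\big(\tau_wF_w(Gq)_w\big)
+C\mu_w|F_w|^2\sum_{y\in O}\mu_y|G_{wy}|^2|F_y|^2+C\mu_w^{3/2}|F_w|^2,
\]
where $q=|F|^2\bar F$. By \eqref{46}, $\|q\|_2\le C\delta^2$. Hence the first
term has drift at most $C\delta^3$ by \eqref{htilde}, and size $C\delta^3$ by
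\eqref{star}. The other two terms are at most $C\mu_w|F_w|^2$, so they have size
$C\delta^{40}$. The drift of the third is at most $C\delta^{40}$. For the
second we apply \eqref{mix} to $f=1_\Omega|F|^2$, noting that $\|f\|_1\le C$.
The sites $y\notin\Omega$ contribute negligibly, by \eqref{local} and Lemma
\ref{init}(ii). So its drift is at most $C(\epsilon\Phi+\delta^4)$.

We sum over the last two stages, at whose beginning $\Phi\le\delta^3$. By
\eqref{conc} and Gronwall's inequality,
\[
\Phi\le C\delta^3R^{C'\epsilon}\log^2R ,
\]
with $C'$ independent of $\epsilon$. We fix $\epsilon<1/10$ such that
$C'\epsilon\le\beta/4$. Columns are treated in the same way, and (b) follows.

\subsection*{The operator $T$}
Its increment is
\[
-\tau_w(N_w+N_w^t)+\tau_w^2\,T_{\cdot w}T_{w\cdot},\qquad
(N_w)_{xy}=G_{xw}G_{yx}G_{wy},
\]
and has bounded Hilbert--Schmidt norm. The term $\tau_wN_w$ has as drift the
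kernel $-(G\tilde hG)_{xy}G_{yx}$. The rows and columns of $G\tilde hG$ have
$\ell^2$ norm at most $C\delta$. By Schur's test this drift has norm at most
$C\delta$. By \eqref{star} and \eqref{ward},
\[
\sum_w\mu_w\|N_wf\|_2^2\le C\delta^2\sum_w\mu_w\|G_{w\cdot}f\|_2^2
\le C\delta^2\|f\|_2^2 ,
\]
where $G_{w\cdot}f$ is the pointwise product. The adjoint and the transpose
satisfy the same bound. So the first-order terms have size $C\delta$. The last
term has drift at most $C\|T\|^2\le C\delta$ and size $C\delta^{40}$.

At the beginning of the last two stages, the compression of $T$ to $X_{\ge n}$
has norm at most $\delta$, by Lemma \ref{init}(iii), \eqref{local} and Schur's
test. We add the increments, extended by zero, and compress to $O$. This gives
$\|T\|\le C\delta\log^2R$, and hence (c).

\subsection*{The diagonal}
The increment $-\tau_wT_{xw}$ of $h_x$ has drift $(T\tilde h)_x$. By
\eqref{ward}, $T$ is bounded on $\ell^\infty$. Interpolation with (c) gives
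$\|T\tilde h\|_p\le C\delta^{1/p}\delta^{1.15}$. By \eqref{size} the increment
has size $C\delta^{5/4}$. Therefore
\[
\|1_Yh\|_p\le C\delta^{1.15+1/p}\log R+C\delta^{1.25-0.05}\log^2R
\le\delta^{1.15},
\]
which is (d).

\subsection*{The network}
Fix $w$ and put $a=G^\circ_{\cdot w}$, $b=G^\circ_{w\cdot}$. By \eqref{ward},
$\|a\|_2^2=\|b\|_2^2=:s_w=1+O(\delta)$. Define
\begin{align*}
\cN_w(f,g)&=\sum_{x,y\in O}\mu_x\mu_y\overline{G_{xy}}\,a_xb_y(f_x-f_y)(g_x-g_y),\\
\cS_w(f)&=\min_{t\in\R}\frac12\sum_{x\in O}\mu_x(|a_x|^2+|b_x|^2)(f_x-t)^2 .
\end{align*}
Neither form depends on $f_w$. The choice $t=f_w$ shows that
\begin{equation}\label{stars}
\sum_{w\in Y}\mu_w\cS_w(f)\le2\cE(f).
\end{equation}
If $t$ is the mean of $f$ for the weights $\mu_x|a_x|^2$, then
\[
\sum_{x,y}\mu_x\mu_y|a_x|^2|b_y|^2(f_x-f_y)^2
=s_w\sum_x\mu_x(|a_x|^2+|b_x|^2)(f_x-t)^2\ge2s_w\cS_w(f).
\]
The terms of $\cE(f)$ that involve $w$ have minimum $\mu_w\cS_w(f)$ over $f_w$.
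Squaring \eqref{step}, we find that the new energy satisfies
\begin{equation}\label{kron}
\cE'(f)\ge\min_{f_w}(\cE+\cD_w)(f),\qquad
\cD_w:=-\Re(\tau_w\cN_w)+(s_w|\tau_w|^2-\mu_w)\cS_w .
\end{equation}
By (e), $\cE$ is positive definite. Let $D_w$ be the self-adjoint operator which
represents $\cD_w$ in the scalar product $\cE$. We claim that
\begin{equation}\label{claim}
D_w\text{ has drift at most }C\delta\text{ and size }C\delta,\qquad
\|D_w\|_{\HS}\le CR .
\end{equation}

\emph{Drift.} The second term of $\cD_w$ is controlled by \eqref{stars}, since
$\E(s_w|\tau_w|^2-\mu_w)=O(\delta\mu_w)$. For the first, let $K=[f,G^\circ]$, so
that $\|K\|_{\HS}^2=2\cE(f)$. By the Leibniz rule,
\[
\Big|\sum_w\mu_w\tilde h_w\cN_w(f,f)\Big|
=\big|\scal{K,[f,G^\circ\tilde hG^\circ]}_{\HS}\big|\le C\delta\,\cE(f).
\]

\emph{Size.} We must bound $\sum_w\sup_g|\cD_w(f,g)|^2$, the supremum being over
$\cE(g)\le1$. For such $g$, \eqref{sob} gives
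$|\sum_x\mu_xu_xg_x|^2\le C(\|u\|_2^2+\delta^4\|u\|_1^2)$. The part of
$\cN_w(f,g)$ containing $g_x$ has this form, with
\[
u_x=a_xq_{xw},\qquad q_{xw}=(G^\circ\overline{K_{x\cdot}})_w .
\]
Moreover $\|u\|_1^2\le C\sum_x\mu_x|q_{xw}|^2$. By \eqref{star}, this part
contributes at most
\[
C\sum_{x,w}\mu_x\mu_w(|G_{xw}|^2+\delta^4)|q_{xw}|^2
\le C\delta^2\sum_x\mu_x\|K_{x\cdot}\|_2^2\le C\delta^2\cE(f).
\]
The part containing $g_y$ is symmetric. For $\cS_w(f,g)$ we have
$u=\frac12(|a|^2+|b|^2)(f-t)$, with the minimizing $t$. Thus
$\|u\|_2^2+\|u\|_1^2\le C\cS_w(f)$, and the contribution is at most
$C\sum_w\mu_w^2\cS_w(f)\le C\delta^2\cE(f)$.

\emph{Hilbert--Schmidt norm.} The same formulas and the Cauchy--Schwarz
inequality give
\[
|\cD_w(f,g)|^2\le C\cE(f)\sum_x\mu_x(|a_x|^2+|b_x|^2)g_x^2 .
\]
By \eqref{sob}, the sum of $g_x^2$ over an $\cE$-orthonormal basis is at most
$C/\mu_x$. Hence $\|D_w\|_{\HS}^2\le C\sum_x(|a_x|^2+|b_x|^2)\le CR^2$, by
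\eqref{local} and Lemma \ref{init}(ii). This proves \eqref{claim}.

Let $\hat u$ be the maximizer in the definition of $\cG(u)$, so that
$\cE(\hat u)=\cG(u)$. If $u_w=0$, then \eqref{kron} and $\|D_w\|\le1/2$ yield
\[
\cG'(u)\le\cE\big(\hat u,(1+D_w)^{-1}\hat u\big)
\le\cG(u)+\cE\big(\hat u,(-D_w+2D_w^2)\hat u\big).
\]
To add these errors we move them to a fixed space. Let $\mathcal K$ be the space
of real functions on $\Omega$ with the scalar product $\cG^0$. Let $J$ be the
orthogonal projection in $\mathcal K$ onto the functions supported in $O$,
followed by the map $u\mapsto\hat u$. It does not depend on $w$, and
$\|J\|^2\le2$ by (e). Hence the operators $Z_w=J^*(-D_w+2D_w^2)J$ on
$\mathcal K$ also satisfy \eqref{claim}. For $u$ supported in the current open
set, iteration and \eqref{conc} give
\[
\cG(u)\le\cG^0(u)+\Big\langle u,\sum_{\text{all steps}}Z\,u\Big\rangle_{\mathcal K}
\le\Big(1+C\sum_n\delta_n\log^2R_n\Big)\cG^0(u).
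\]
For large $R_0$ this is (e). So the process is never stopped, and Proposition
\ref{flow} is proved. \qed

\section{Estimates on the absorbing Green function}\label{s4}

We turn to Lemma \ref{init}. Put $L=H_\X(E)-E$, $\Pi=\sum_x\Pi_x$ and
$c_E=\hat\varphi(E)^2$. On the lattice, $\Pi=1$ and we put $c_E=1$. The first
lemma says that $\Pi$ acts as the constant $c_E$ near the energy shell.

\begin{lemma}\label{avg}
Let $0<b\le1$ and assume that $|B|\le Cb$ within distance $b^{-1/2}$ of the
support of $\psi_2$. Put $\psi_j'=(H_0-E)\psi_j$. Then
\[
|\scal{\psi_1,(\Pi-c_E)\psi_2}|\le C\big(\|\psi_1'\|\|\psi_2\|
+\|\psi_1\|\|\psi_2'\|+b^{1/2}\|\psi_1\|\|\psi_2\|\big).
\]
\end{lemma}

\begin{proof}
Let first $\bA=0$. By Poisson summation,
\[
\widehat{\Pi\psi}(k)=\hat\varphi(|k|)\sum_{l\in2\pi\Z^2}
\hat\varphi(|k+l|)\hat\psi(k+l).
\]
With $Q=P_{(-\pi,\pi)}(D)$ this gives $Q\Pi Q=\hat\varphi(D)^2Q$. Both
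$\|(1-Q)\psi\|$ and $\|(\hat\varphi(D)^2-c_E)\psi\|$ are at most
$C\|(D-E)\psi\|$. So the claim holds without its last term. In general, insert a
partition of unity $\sum\chi_k^2=1$ with supports of diameter $b^{-1/2}$. The
commutators cost $O(b^{1/2})$. Near each relevant support there is a gauge with
$|\bA|\le Cb^{1/2}$. In this gauge $H_0$ and $\Pi$ differ there from their free
versions by $O(b^{1/2})$.
\end{proof}

In particular $\|\psi\|\le C(\|\Pi\psi\|+\|(H_0-E)\psi\|)$ for large $R_0$. We
apply this to $\mu^{1/2}\psi$. Since $\mu$ and $|\nabla\log\mu|$ are small, and
\[
\Im m\sum_x\mu_x|\scal{\varphi_x,\psi}|^2=-\Im\scal{\psi,L\psi}
\le\|\mu^{1/2}\psi\|\|\mu^{-1/2}L\psi\|,
\]
we obtain $\|\mu^{1/2}\psi\|\le C\|\mu^{-1/2}L\psi\|$. The same holds for $L^*$.
As $\inf\mu>0$, the operator $L$ is invertible. If $\phi$ is real and bounded
and $|\nabla\phi|\le c_0\mu$, then
$\|\mu^{-1/2}(e^\phi Le^{-\phi}-L)\mu^{-1/2}\|\le Cc_0$. For small $c_0$ it
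follows that
\begin{equation}\label{CT}
\|\mu^{1/2}e^\phi L^{-1}e^{-\phi}\mu^{1/2}\|\le C ,
\end{equation}
and likewise for $L^*$. Because $2\gamma<1$, we may include a term
$\pm\frac12\log\mu$ in $\phi$. This gives $\|\mu(L^*)^{-1}\|\le C$. The choice
$\phi=cr^{-2\gamma}\min(|\xi-y|,r)-\frac12\log\mu$ gives Lemma \ref{init}(ii).

Next we find the leading term of $G^0$. For a unit vector $\bn$ let
$k(\bn)=E\bn$ in the Dirac case. On the lattice, let $k(\bn)$ be the point of
the curve $\mathsf e(k):=2\cos k_1+2\cos k_2=E$ at which
$\nabla\mathsf e=v(\bn)\bn$ with $v(\bn)>0$. In both cases $k(\bn)$ traces a
smooth curve with non-vanishing curvature.

\begin{lemma}\label{wkb}
Fix a site $y$ and use the radial gauge centered at $y$. Write $\rho=\rho_y$,
$\mu=\mu_y$, $r=|x-y|$ and $\bn=(x-y)/r$. Then $G^0_{xy}=g_x^++\varepsilon_x^+$
and $G^0_{yx}=g_x^-+\varepsilon_x^-$, where:
\begin{itemize}
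\item[(1)] $\sup_x|\varepsilon^\pm_x|^2+\mu\sum_x|\varepsilon_x^\pm|^2\le\rho^{-c}$
and $g_y^\pm=m+O(\mu)$.
\item[(2)] $|g_x^\pm|\le C\scal r^{-1/2}e^{-c\mu r}$, and
$|g_x^\pm|\ge cr^{-1/2}e^{-C\mu r}$ for $r\ge C$.
\item[(3)] Let $C\le l\le\min(r^{1/4},\rho^c)$. If $x'$ has the same spin index
as $x$ and $|x'-x|\le2l$, then
\[
g_{x'}^+g_{x'}^-=g_x^+g_x^-\,e^{2ik(\bn)\cdot(x'-x)}\big(1+O(l^{-1})\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Put $z=E+c_Em\mu$, $r_*=\mu^{-1}\log^2\rho$, $b=\rho^{-\alpha}$ and $\eta=br_*$.
The assumption $2\gamma<\alpha$ gives $\eta\le\rho^{-c}$. We first construct a
function $\psi$, supported within distance $r_*$ of $y$, such that
\begin{equation}\label{quasi}
\|\psi\|\le C\mu^{-1/2},\qquad\|(H_0-z)\psi-\varphi_y\|\le C\eta\mu^{1/2}.
\end{equation}
Let $\psi^0=(D-z)^{-1}\varphi^0_y$. Let $\chi$ be a cutoff to the disc of radius
$r_*$ about $y$, equal to $1$ on the disc of half that radius.

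\emph{The Dirac case.} We use polar coordinates $(r,\theta)$ about $y$. Let
$\mathsf H_0,\mathsf H_1$ be the Hankel functions of the first kind, and let $s$
be the spin index of $y$. For $r\ge1/2$, the mean value property of the
Helmholtz equation gives
\begin{equation}\label{hankel}
\psi^0=\tfrac{iz}4\hat\varphi(z)
\big(\mathsf H_0(zr)+i\mathsf H_1(zr)\,\bs\cdot\bn\big)e_s .
\end{equation}
Hence $|\psi^0|\le C\scal r^{-1/2}e^{-c\mu r}$, and
$\psi^0_j:=(-i\partial_j-En_j)\psi^0$ obeys the same bound with an extra factor
$\scal r^{-1}+\mu$.

The rays are bent by the field, so we solve the eikonal equation to high order.
Write $F\in\mathcal O_k$ if $|(r\partial_r)^i\partial_\theta^jF|\le C_{ij}(br)^k$
for $r\le r_*$ and all $i,j$. We have $\bA=A\bn^\perp$ with $A\in\mathcal O_1$.
Let $Q(t)=E\sqrt{1-t^2/E^2}-E$ and define
\[
S_0=0,\qquad t_k=r^{-1}\partial_\theta S_k-A,\qquad S_{k+1}=\int_0^rQ(t_k)\,dr' .
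\]
By induction $t_k\in\mathcal O_1$ and $t_k-t_{k-1}\in\mathcal O_{k+1}$. Fix $k$
with $\eta^k\le b$. Put $S=S_k$, $\vartheta=\arcsin(t_k/E)\in\mathcal O_1$ and
$M=e^{-i\vartheta\sigma_3/2}$. Up to $O(b)$, the vector $E\bn+\nabla S-\bA$ is
$E\bn$ rotated by $\vartheta$. That is,
$\bs\cdot(E\bn+\nabla S-\bA)M=ME\,\bs\cdot\bn+O(b)$. Since $\nabla M=O(b)$, we get
\[
(H_0-z)e^{iS}M\psi^0=e^{iS}\Big(M\varphi_y^0+\sum_j[\sigma_j,M]\psi^0_j
+O(b)|\psi^0|\Big).
\]
As $M-1=O(br)$ and $b\le\eta\mu$, the function $\psi=\chi e^{iS}M\psi^0$
satisfies \eqref{quasi}.

Extend $S$ to the plane with Lipschitz constant $C\eta^2$, and put
$g_x^+=e^{iS(x)}\scal{\varphi_x^0,\psi^0}$. Then
$\scal{\varphi_x,\psi}=g_x^++O(\eta\scal r^{-1/2}e^{-c\mu r})$. For $r\ge1$, the
number $\scal{\varphi_x^0,\psi^0}$ is $\hat\varphi(z)$ times a component of
\eqref{hankel} at $x$. The same construction with $\bar z$ and $-E\bn$ in place
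of $z$ and $E\bn$ serves for $L^*$. It leads to
$g_x^-=e^{-iS'(x)}\scal{\varphi_y^0,(D-z)^{-1}\varphi_x^0}$ with a similar phase
$S'$. Now (2) and (3) follow from the asymptotics of the Hankel functions.

\emph{The lattice case.} We have $\|\psi^0\|^2=\Im m(z)/\Im z\le C/\mu$, and the
Combes--Thomas bound gives $\|e^{c\mu r}\psi^0\|\le C/\mu$. So $\psi=\chi\psi^0$
satisfies \eqref{quasi}. Write
\[
\psi^0(x)=\frac{ir}{4\pi^2}\int_0^\infty\!\!\int
e^{ir(k\cdot\bn-t(\mathsf e(k)-E))}\,e^{i(z-E)rt}\,dk\,dt .
\]
Up to $O(r^{-\infty})$, we may first cut off to $\mathsf e(k)$ near $E$. By
integration by parts in $k$ we may then cut off to $c\le t\le C$. There all
$t$-derivatives of the last factor are uniformly bounded, since
$|z-E|\le C\Im z$. The only critical point is $(k(\bn),1/v(\bn))$, and it is
non-degenerate because of the curvature. Stationary phase gives
\[
\psi^0(x)=a(\bn)r^{-1/2}e^{irk(\bn)\cdot\bn+i(z-E)r/v(\bn)}+O(r^{-3/2}),
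\]
with $a$ smooth and nowhere zero. Let $g^+=g^-$ be the leading term for
$r\ge\mu^{-1/4}$, and $\psi^0$ otherwise. The gradient of $rk(\bn)\cdot\bn$ is
$k(\bn)$, so (2) and (3) hold.

\emph{The error.} In both cases the difference $\scal{\varphi_x,\psi}-g_x^+$
satisfies the bound in (1). On the support of $\psi$ we have
$\mu_x=\mu(1+O(\eta))$. Therefore
\[
L\psi-\varphi_y=\psi_1-m\mu(\Pi-c_E)\psi,\qquad\|\psi_1\|\le C\eta\mu^{1/2}.
\]
We pair this with $u=(L^*)^{-1}f$. Let $U$ be the norm of $u$ on the disc of
radius $\rho/2$ about $y$. Let $\chi_1$ be a cutoff to the disc of radius
$\rho/3$, equal to $1$ on the disc of radius $\rho/4$. Then
$\|(H_0-E)\chi_1u\|\le\|f\|+C\mu U$ and $\|(H_0-E)\psi\|\le C$. Lemma \ref{avg}
yields
\[
|\scal{f,\psi-L^{-1}\varphi_y}|\le C\mu^{1/2}\big(\|f\|+(\eta+\mu^{1/2})U\big).
\]
By \eqref{CT}, $U\le C\|f\|/\mu$. Hence
$\|\psi-L^{-1}\varphi_y\|\le\rho^{-c}\mu^{-1/2}$, and the same holds for the
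adjoint. This bounds the sum in (1). It also shows that
$\|(L^*)^{-1}\varphi_x\|\le C\mu_x^{-1/2}$ for every $x$. Taking $f=\varphi_x$
now bounds the supremum in (1) for $r\le\rho$. For $r>\rho$ we use Lemma
\ref{init}(ii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{init}]
All the statements are gauge invariant. Part (ii) was proved above. It allows us
to restrict sums to $|x-y|\le\rho_y/3$, where $\mu_x$ and $\mu_y$ are
comparable. Part (i) then follows from (1) and (2) of Lemma \ref{wkb}.

\emph{Part} (iii). Let $l$ be an integer of order $R_n^{c'}$, with $c'$ small.
Divide the sites into blocks $\Lambda$, each consisting of the sites with a
given spin index in a square of side $l$. Pick $x_\Lambda\in\Lambda$. In the
notation of Lemma \ref{wkb}, let $t_{\Lambda y}=g^+_{x_\Lambda}g^-_{x_\Lambda}$
if $l^4\le|x_\Lambda-y|\le\rho_y/3$, and $t_{\Lambda y}=0$ otherwise. Let
$\bn_{\Lambda y}$ be the direction of $x_\Lambda-y$. Define
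\[
(T'f)_y=\sum_\Lambda t_{\Lambda y}\hat f_\Lambda(\bn_{\Lambda y}),\qquad
\hat f_\Lambda(\bn)=\sum_{x\in\Lambda}\mu_xf_xe^{2ik(\bn)\cdot(x-x_\Lambda)}.
\]
By Lemma \ref{wkb}, the weighted absolute row sums of $T^0-T'$ on $X_{\ge n}$
are $O(l^{-1})$, and its column sums are $O(1)$. So $\|T^0-T'\|\le Cl^{-1/2}$
there.

Put $\mu_\Lambda=\mu_{x_\Lambda}$. Since
$\sum_\Lambda\mu_\Lambda l^2|t_{\Lambda y}|\le C$, the Cauchy--Schwarz inequality
gives
\begin{align*}
\|T'f\|_2^2&\le C\sum_\Lambda\frac1{\mu_\Lambda l^2}
\sum_y\mu_y|t_{\Lambda y}||\hat f_\Lambda(\bn_{\Lambda y})|^2\\
&\le C\sum_\Lambda\frac1{\mu_\Lambda l^2}
\Big(\int_{S^1}|\hat f_\Lambda|^2d\bn+l^{-3}\|1_\Lambda f\|_1^2\Big).
\end{align*}
In the second step we used (2) and compared the sum over $y$ with an integral in
polar coordinates; the direction varies by $O(l^{-4})$ over a unit cell. By the
curvature, $|\int_{S^1}e^{2ik(\bn)\cdot\xi}d\bn|\le C\scal\xi^{-1/2}$. By Schur's
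test the bracket is then at most $C\mu_\Lambda l^{3/2}\|1_\Lambda f\|_2^2$. Thus
$\|T'\|\le Cl^{-1/4}$.

\emph{Part} (iv). Tile the plane by the maximal dyadic squares $Q$ whose side
$l_Q$ is at most $1/\mu$ throughout $Q$. Then $l_Q$ is comparable to $1/\mu$ on
$Q$ and on every square $Q'$ touching $Q$. Let $\cE_Q$ be the part of $\cE^0(f)$
with $x\in Q$, and let $f_Q$ be the mean of $f$ over the sites of $Q$.

Fix $y\in Q\cup Q'$. By (1), (2) and Chebyshev's inequality,
$|G^0_{xy}|^2\ge c/l_Q$ for at least two thirds of the sites $x\in Q$. So any
two sites $y,y'\in Q\cup Q'$ share at least one third of these $x$. Writing
$f_y-f_{y'}=(f_y-f_x)+(f_x-f_{y'})$ and averaging, we get
\begin{equation}\label{poinc}
\sum_{y\in Q}\mu_y(f_y-f_Q)^2\le C\cE_Q,\qquad(f_Q-f_{Q'})^2\le C\cE_Q/l_Q .
\end{equation}

Let $x\in\Omega$ lie in the square $Q_0$. Draw a ray from $x$, with direction
$\bn$ uniform among those with $\bn\cdot x\ge0$. Stop it at the first square
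disjoint from $\Omega$; there $f$ vanishes. Along the ray
$\rho(\xi)\ge c\max(\rho_x,|\xi-x|)$. It visits $Q$ with probability
$p_Q\le Cl_Q/(l_Q+\operatorname{dist}(x,Q))$. Summing \eqref{poinc} along the ray
and averaging over $\bn$ gives
\[
f_{Q_0}^2\le C\cE^0(f)\sum_Q\frac{p_Q^2}{l_Q}
\le C\cE^0(f)\int\frac{d\xi}{\scal\xi^2\max(\rho_x,|\xi|)^{2\gamma}}
\le C\rho_x^{-\gamma}\cE^0(f).
\]
The integral converges precisely because $\gamma>0$. Together with \eqref{poinc}
this proves
\begin{equation}\label{rough}
\cG^0(u)\le C\big(\|u\|_2^2+\|\rho^{-\gamma/2}u\|_1^2\big).
\end{equation}

It remains to improve the first constant. Recall that $\cE^0(f)=\scal{f,(d-P)f}$.
With $v=u/d$ we have $u=(d-P)v+Pv$, and therefore
\[
\cG^0(u)=\scal{u,v}+\scal{v,Pv}+\cG^0(Pv).
\]
For $u$ supported in $X_{\ge n}$, parts (i) and (ii) give $d=1+O(R_n^{-c})$ on
its support, and $\|Pv\|_2+\|\rho^{-\gamma/2}Pv\|_1\le CR_n^{-c}\|u\|_1$. Applying
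\eqref{rough} to $Pv$ finishes the proof.
\end{proof}

\section{Tunneling estimates and localization}\label{s5}

We return to the original operator \eqref H, under the assumptions of Theorem
\ref{loc}. Now the gaps between the local Landau levels survive the disorder.
They form barriers in the spirit of \cite{SS}; compare also \cite{CHSV,CPS}.

\begin{lemma}\label{barrier}
Let $I\subset\R\setminus\{0\}$ be compact. There is $c_2>0$ such that almost
surely the following holds for all large dyadic $R$, with $b=R^{-\alpha}$. For
each $E\in I\cap b^2\Z$ there is a smooth radial function $0\le\theta\le1$, equal
to $0$ for $|\xi|\le R$ and to $1$ for $|\xi|\ge2R$, such that
\[
\|[H,\theta]P_{[E-c_2b,E+c_2b]}(H)\|\le Ce^{-cR^{1-2\alpha}} .
\]
\end{lemma}

\begin{proof}
For a constant field $B'$, the Dirac operator $H'$ has eigenvalues
$\pm\sqrt{2nB'}$, $n\ge0$. Each eigenprojection has density $B'/2\pi$
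\cite{Th}, so it carries weight at most $CB'$ in any state $\varphi_x$. On
$[R,2R]$ the radial derivative of $E^2/2B$ is of order $R^{\alpha-1}$. Hence
there is an annulus $\mathcal A\subset\{R\le|\xi|\le2R\}$ of width
$cR^{1-\alpha}$ on which $E$ has distance at least $cb$ from all the numbers
$\pm\sqrt{2nB(\xi)}$.

Let $l=R^{(2\alpha+1)/4}$, so that $1/b\ll l\ll R^{1/2}$. Cover $\mathcal A$ by
discs of radius $l$ with bounded overlap. For each disc let $B'$ be a value of
$B$ on its intersection with $\mathcal A$. In a suitable gauge
$H_0-H'=O(bl^2/R)=o(b)$ on the double disc. Let $W'$ be the sum of the impurity
terms that meet the double disc, and let $u_x=|H'-E|^{-1/2}\varphi_x$. Then
$\|u_x\|^2\le C\log R$ and $\sum_x|u_x\rangle\langle u_x|\le C/b$. So
$|H'-E|^{-1/2}W'|H'-E|^{-1/2}$ is a sum of independent centered operators with
total variance at most $CR^{\alpha-2\gamma}\log R\le R^{-c}$. By Lemma
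\ref{freed} and the Borel--Cantelli lemma, almost surely its norm is at most
$1/2$ for all large $R$ and all the energies and discs considered. In that case
$\|(H'+W'-E)^{-1}\|\le C/b$. Patching with a partition of unity costs
$O(1/l)=o(b)$. We obtain
\[
\|(H-E)\psi\|\ge4c_2b\|\psi\|\quad\text{for $\psi$ supported in }\mathcal A .
\]

Let $P$ be the spectral projection in the statement. We can fit
$cR^{1-2\alpha}$ nested radial cutoffs $\chi_j$ into $\mathcal A$, all equal to
$1$ on its middle third, with $[H,\chi_j]=[H,\chi_j]\chi_{j+1}$ and
$\|[H,\chi_j]\|\le c_2b$. The last inequality gives
$4\|\chi_jP\|\le\|\chi_jP\|+\|\chi_{j+1}P\|$. We iterate this, and let $\theta$
pass from $0$ to $1$ well inside the middle third.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loc}]
Split $f$ into $O(1/b)$ pieces $f_k$, with $|f_k^{(j)}|\le C_jb^{-j}$, each
supported in one of the energy windows of Lemma \ref{barrier}. The impurity term
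is bounded and has finite range, so
$\|\scal\xi^Ke^{-itH}\psi\|\le C_K\scal t^K$ for every $K$. By Fourier inversion
$\|\scal\xi^Kf_k(H)\psi\|\le C_Kb^{-K}$. Since $bR=R^{1-\alpha}$, Duhamel's
formula for $\theta e^{-itH}f_k(H)\psi$ yields
\begin{equation}\label{tail}
\|1_{\{|\xi|\ge2R\}}e^{-itH}f(H)\psi\|\le C_KR^{-K}+C|t|e^{-cR^{1-2\alpha}} .
\end{equation}
Summing over dyadic $R\ge C(\log(2+|t|))^{1/(1-2\alpha)}$ gives the moment bound.

Let $\nu$ be the spectral measure of $\phi=f(H)\psi$. For small dyadic $\eta$,
call an interval $J$ of the grid $\eta\Z$ \emph{heavy} if $\nu(J)\ge\eta^3$. Let
$g_J$ be a rescaled bump function, equal to $1$ on $J$ and supported in its
triple. Apply \eqref{tail} with $R$ of order $\eta^{-1/4}$. By Fourier inversion,
$g_J(H)\phi$ has norm $O(\eta^2)$ outside the disc of radius $2R$. For heavy $J$
its full norm is at least $\eta^{3/2}$. These vectors split into three
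orthogonal families. By \eqref{trace} there are therefore at most $C\eta^{-1/2}$
heavy intervals.

By the Borel--Cantelli lemma, almost every $E$ satisfies
$\nu([E-\eta,E+\eta])\le C\eta^3$ for all small $\eta$. Hence
\begin{equation}\label{SW}
\int\frac{d\nu(E')}{(E-E')^2}<\infty\quad\text{for almost every }E .
\end{equation}
Since $f$ is arbitrary, \eqref{SW} also holds for the spectral measure of any
Schwartz function. In particular $\sigma_{ac}(H)=\emptyset$.

The theorem of Simon and Wolff \cite{SW} states that if \eqref{SW} holds for
$\varphi_x$, then the spectral measure of $\varphi_x$ for $H+t\Pi_x$ is pure
point for almost every $t$. If the couplings have a density, Fubini's theorem
shows that $H$ is almost surely pure point on the reducing subspace generated by
the $\varphi_x$. On its orthogonal complement $H$ coincides with $H_0$, which has
pure point spectrum.
\end{proof}

\end{document}
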